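\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\Scal{\mathrm{scal}}
\def\DF{\mathrm{DF}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{About manifolds of general type without\\ constant scalar curvature K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We construct projective manifolds of general type, in every dimension at least three, on which no K\"ahler class contains a constant scalar curvature or extremal metric.
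\end{abstract}

Let $X$ be a compact K\"ahler manifold. One can ask whether \emph{at least one} of its K\"ahler classes contains a constant scalar curvature K\"ahler (cscK) metric, or more generally an extremal metric. The negative examples that we know of in the literature are all uniruled, starting with those of M.\ Levine \cite{Le} and of D.\ Burns and P.\ de Bartolomeis \cite{BdB}. For non-uniruled manifolds there is instead a series of existence results, which begins with the theorems of Aubin and Yau. W.\ Jian, Y.\ Shi and J.\ Song \cite{JSS} found cscK metrics when $K_X$ is semiample, and Z.\ Sj\"ostr\"om Dyrefelt \cite{SD2} and J.\ Song \cite{So} did so when $K_X$ is nef. The existence of an extremal metric survives equivariant blow-ups of points and submanifolds, and resolutions of Fano type \cite{AP,SS,BJT}. In particular every non-uniruled K\"ahler surface has a cscK metric. Recently Sj\"ostr\"om Dyrefelt \cite{SD3} proved that every projective variety has some smooth birational model with a cscK metric. J.\ Ross \cite{Ro} discovered unstable polarizations on surfaces of general type, but these surfaces have cscK metrics in other classes. These works leave open whether every non-uniruled projective manifold, or at least every manifold of general type, carries a cscK metric.

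We show that the answer is no. For all $n\geq 3$ and $0\leq\kappa\leq n$ we obtain a projective $n$-fold of Kodaira dimension $\kappa$ with no extremal metric in any K\"ahler class (Theorem \ref{main} and Corollary \ref{alldim}). For instance, any smooth sextic in $\PP^4$ has such a birational model, and the small deformations of this model have no extremal metric either (Theorem \ref{defo}).

The use of many points of equal weight is suggested by a device of J.\ Keller \cite[Section 3.1]{Ke}. He cancels the excess degree of the destabilizing subbundle of a rank 2 bundle over a curve by choosing, at many points, lines transversal to that subbundle, all with the same weight. He uses it to produce conical cscK metrics on ruled manifolds. A similar cancellation occurs in the normal bundle of a curve $\Gamma$ in a threefold, where the lines are the tangents of a second curve that we blow up. If the weight of this blow-up is large enough, then $\Gamma$ destabilizes the threefold, like the curves of high genus of \cite{Ro,PR}. But a K\"ahler class is free to make that weight small. We remove this freedom by a chain of flops. The fact that local choices of small modifications force inequalities between such weights goes back to H.\ Hironaka \cite{Hi}. Here they are arranged to leave a narrow but non-empty K\"ahler cone.

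\medskip
\noindent {\bf Conventions}: The Ricci form is normalized to represent $c_1(X)$ and $\Scal(\omega)$ is its trace. On a threefold the mean scalar curvature of a class $\alpha$ is thus $\hat s_\alpha=-3K_X\cdot\alpha^2/\alpha^3$. Threefolds are smooth and connected, and pull-backs of classes are often omitted from the notation.

\section{Transversal flags and flops}\label{S1}

\subsection{Definition of a polyhedral threefold}\label{poly}

\begin{definition}
A projective threefold $Y$ is \emph{polyhedral} if it contains irreducible curves $\ell_1,\dots,\ell_s$ such that every class of $H^{1,1}(Y,\RR)$ which is non-negative on these curves is nef.
\end{definition}

On such a threefold a $(1,1)$-class vanishing on all curves is zero, so $H^{1,1}(Y,\RR)$ is spanned by divisors. Every projective threefold with $b_2=1$ is polyhedral. Smooth quintics and sextics in $\PP^4$ give examples of Kodaira dimension $0$ and $3$. For Kodaira dimension $1$, take a general hypersurface of bidegree $(3,4)$ in $\PP^1\times\PP^3$ containing a curve $\PP^1\times\{pt\}$. For Kodaira dimension $2$, take a smooth hypersurface of bidegree $(4,3)$ in $\PP^2\times\PP^2$. In the last two cases $H^2$ is spanned by the two hyperplane classes and each projection contracts a curve, which provides $\ell_1$ and $\ell_2$. All four examples are simply connected.

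We fix a polyhedral threefold $Y$ and a very ample divisor $H$ with $H^1(Y,H)=0$. Taking $H$ ample enough, we also fix an irreducible surface $T\in|H|$ that contains all the $\ell_j$ and has finitely many singular points. If $b_2(Y)=1$, we take $T$ smooth, $s=1$ and $\ell_1\subset T$.

\subsection{Construction of a chain of curves}

\begin{lemma}\label{curves}
Let $\rho\colon Y_1\to Y$ be the blow-up of finitely many points, with exceptional divisor $P$. Let $\Sigma\subset P$ be a non-empty finite set, and $Z\subset Y_1\setminus \Sigma$ a closed subset of $Y_1$ of dimension at most $1$. There is a smooth irreducible curve in $Y_1$, disjoint from $Z$, that meets $P$ transversally and exactly along $\Sigma$.
\end{lemma}
\begin{proof}
Let $x\in\Sigma$ lie on the component $P'$ of $P$. Two general members of $|2H-P'|$ through $x$ cut out a smooth curve. It meets $P$ only at $x$, transversally, and it misses any prescribed curve not containing $x$. We get in this way a smooth, possibly disconnected, curve $\gamma$ with $\gamma\cap P=\Sigma$ as schemes.

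A general sufficiently ample surface $S\supset\gamma$ is smooth and irreducible, and $S\cap Z$ is finite. Let $\sigma$ be the canonical section of $\cO_S(\gamma)$ and consider
$$\sigma\cdot H^0(Y,aH)+H^0(S,\cO_S(\gamma-P+aH))\ \subset\ H^0(S,\cO_S(\gamma+aH)).$$
For $a$ large the second summand embeds $S\setminus P$, because $\rho_*\cO_S(\gamma-P)$ is coherent and $\rho$ is an isomorphism off $P$. Let $C$ be the zero divisor of a general element. By Bertini's theorem $C\setminus P$ is smooth, irreducible and disjoint from $Z$. Along each component of $P$ the element is a non-zero constant multiple of $\sigma$. Hence $C\cap P=\Sigma$ as schemes, and $C$ is smooth and transversal to $P$ at these points.
\end{proof}

Choose distinct points $p_1,\dots,p_5\in Y\setminus T$ and a smooth point $p_6$ of $T$ outside the $\ell_j$. Let $\rho\colon Y_1\to Y$ be their blow-up, with exceptional planes $P_1,\dots,P_6$. In each $P_i$ choose a triangle with vertices $x_i,y_i,y_i'$. We take $y_6,y_6'$ on the line $e\subset P_6$ of directions tangent to $T$.

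The quadratic transformation based at $x_i,y_i,y_i'$ maps $P_i$ to a plane $\check P_i$. It contracts the sides of our triangle to the vertices of a triangle in $\check P_i$, and identifies the complements of the two triangles. Fix a general pencil of curves of degree $15$ in $\check P_1$. Its $225$ base points are distinct and lie off the triangle, so they form a subset $\Sigma$ of $P_1$.

We want pairwise disjoint smooth irreducible curves $C_0,\dots,C_6\subset Y_1$ that meet $\bigcup P_i$ transversally and exactly at the following points:
$$\begin{array}{ll}
C_0: & x_1,\\
C_i\ (1\leq i\leq 4): & y_i,\ y_i',\ x_{i+1},\\
C_5: & y_5,\ y_5',\ x_6 \text{ and the points of }\Sigma,\\
C_6: & y_6,\ y_6'.
\end{array}$$
Lemma \ref{curves} provides $C_0,\dots,C_5$, which are fixed from now on. Let $M$ be the largest of their degrees with respect to $H$. Each of them meets one of $P_1,\dots,P_5$, so it meets the strict transform $T_1$ of $T$ in a finite set. This set is disjoint from $e$.

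The last curve depends on a large integer $m$. We take for $C_6$ a general member of the system $|mH-2e|$ on $T_1$ passing through $y_6$ and $y_6'$. For $m$ large this system cuts out $|\cO(2)|$ on $e$, and $|mH-3e|$ embeds $T_1\setminus e$. So $C_6$ is smooth and irreducible, avoids $C_0,\dots,C_5$, and meets $P_6$ as required. Note that $M$ does not depend on $m$.

\subsection{Construction of the threefold}\label{three}

Let $X^\flat$ be the blow-up of $Y_1$ along $C_0,\dots,C_6$, with exceptional divisors $E_0,\dots,E_6$. The fibre of $X^\flat\to Y$ over $p_i$ is the plane $P_i$ blown up at the three vertices, and also along $\Sigma$ if $i=1$. Its normal bundle is the pull-back of $\cO(-1)$. The sides of the triangle become three disjoint $(-1)$-curves on this surface. Their normal bundles in $X^\flat$ are therefore $\cO(-1)^{\oplus2}$.

Let $X$ be the compact complex manifold obtained by flopping these $18$ curves. That is, we blow up each of them and contract the resulting $\PP^1\times\PP^1$ along its other ruling. There is a bimeromorphic morphism $f\colon X\to Y$. The flops contract the three $(-1)$-curves of the surface over $p_i$, so the strict transform $Q_i\subset X$ of $P_i$ is
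$$Q_1\simeq \mathrm{Bl}_\Sigma\check P_1,\qquad Q_i\simeq\check P_i\quad(i\geq2).$$
The fibre $f^{-1}(p_i)$ is the union of $Q_i$ and three flopped curves, each of which meets $Q_i$ transversally at one vertex of the triangle. The other positive-dimensional fibres of $f$ are fibres of the ruled divisors, which we still denote by $E_i$.

Any class of $H^{1,1}(X,\RR)$ can be written
\begin{equation}\label{class}
\alpha=f^*\alpha_0-D,\qquad D=\sum_{i=1}^6h_iQ_i+\sum_{i=0}^6\epsilon_iE_i,
\end{equation}
with $\alpha_0\in H^{1,1}(Y,\RR)$. Its degree on a general fibre of $E_i$ is $\epsilon_i$. On $X^\flat$, the corresponding class has degree $h_i-2\epsilon_i$ on the side $y_iy_i'$, and $h_i-\epsilon_{i-1}-\epsilon_i$ on the other two sides. A flop reverses these signs. So the degrees of $\alpha$ on the flopped curves over $p_i$ are
\begin{equation}\label{flopped}
2\epsilon_i-h_i,\qquad \epsilon_{i-1}+\epsilon_i-h_i,\qquad \epsilon_{i-1}+\epsilon_i-h_i.
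\end{equation}
A general line of $Q_i$ comes from a conic of $P_i$ through the three vertices, and is not affected by the flops. The degree of $\alpha$ on it is
\begin{equation}\label{line}
u_i=2h_i-\epsilon_{i-1}-2\epsilon_i.
\end{equation}
From now on we write
$$u=u_1,\qquad\epsilon=\epsilon_5,\qquad Q=Q_1.$$
Let $L$ be the class of a line on $Q$. Let $R$ be the sum of its $225$ exceptional curves, which are fibres of $E_5$. Then
\begin{equation}\label{restr}
\alpha|_Q=uL-\epsilon R,\qquad Q|_Q=-2L,\qquad K_X|_Q=-L+R.
\end{equation}

\begin{proposition}
The manifold $X$ is projective.
\end{proposition}
\begin{proof}
Pick a rational number $1<\lambda<2$ with $\lambda^4>15$. Set $\epsilon_0=1$ and $\epsilon_i=\lambda^{1-i}$ for $i\geq1$, and take $h_i$ rational and slightly smaller than $2\epsilon_i$. The numbers \eqref{flopped} are positive. For $i\geq2$ the number $u_i$ is close to $(2-\lambda)\epsilon_i>0$. Moreover $u$ is close to $1$, so $u>15\epsilon$. The class
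$$-D|_Q=(u-15\epsilon)L+\epsilon(15L-R)$$
is then ample, since $L$ and the pencil embed $Q$ in $\PP^2\times\PP^1$. Thus $-D$ is ample on every component of every fibre of $f$. It is therefore $f$-ample, and $kH-D$ is ample for $k$ large.
\end{proof}

\subsection{From an unstable to a non-positive normal bundle}

Let $\Gamma_0$ be a smooth member of the pencil that avoids the vertices of the triangle of $\check P_1$. We view it in the blow-up of $Y_1$ along all the $C_i$ except $C_5$. There its normal bundle is an unstable extension
$$0\to F_1\to N_{\Gamma_0}\to F_2\to0,\qquad \deg F_1=225,\quad\deg F_2=-30,$$
where $F_1$ is the normal bundle inside the surface over $p_1$. The tangents of $C_5$ at the points of $\Sigma$ are $225$ lines transversal to $F_1$, as in \cite[Section 3.1.1]{Ke}. Blowing up $C_5$ performs the elementary transformations along these lines. This replaces $F_1$ by $F_1(-\Sigma)\simeq\cO$ and keeps the quotient $F_2$. Let $\Gamma\subset Q$ be the strict transform of $\Gamma_0$. It is disjoint from the flopped curves.

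\begin{lemma}\label{gamma}
The conormal bundle $N_\Gamma^*$ of $\Gamma$ in $X$ is nef, and
$$\deg N_\Gamma=-30,\qquad K_X\cdot\Gamma=210,\qquad\alpha\cdot\Gamma=15(u-15\epsilon).$$
\end{lemma}
\begin{proof}
The curve $\Gamma$ is a fibre of $Q\to\PP^1$, of class $15L-R$. By \eqref{restr} there is an exact sequence $0\to\cO_\Gamma(2L)\to N_\Gamma^*\to\cO_\Gamma\to0$, and an extension of nef bundles is nef. The three numbers are read from \eqref{restr}.
\end{proof}

\section{The K\"ahler cone}\label{S2}

This section does not use the fact that $\Sigma$ is the base locus of a pencil.

\subsection{Inequalities between the weights}

\begin{lemma}\label{lock}
If the class \eqref{class} is K\"ahler, then
\begin{enumerate}
\item[(i)] $0<\epsilon_{i-1}<2\epsilon_i$ and $0<h_i<2\epsilon_i$ for $1\leq i\leq6$,
\item[(ii)] $0<u<16\epsilon$,
\item[(iii)] the class $\alpha_0-m\epsilon_6H$ is nef on $Y$.
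\end{enumerate}
\end{lemma}
\begin{proof}
The $\epsilon_i$ and the numbers \eqref{flopped} and \eqref{line} are positive. Hence $\epsilon_{i-1}+2\epsilon_i<2h_i<4\epsilon_i$, which gives (i). Adding $h_1<2\epsilon_1$ and $h_1<\epsilon_0+\epsilon_1$ we find $u<\epsilon_1$. By (i) we have $\epsilon_1<16\epsilon_5$, which gives (ii).

The curve $\ell_j$ lies on $T$ and avoids the $p_i$. Near it, $C_6$ is cut out on $T$ by a section of $mH$. So its strict transform $\ell_j'$ satisfies $E_6\cdot\ell_j'=mH\cdot\ell_j$. As $D$ is effective and does not contain $\ell_j'$,
$$0<\alpha\cdot\ell_j'\leq(\alpha_0-m\epsilon_6H)\cdot\ell_j .$$
Since $Y$ is polyhedral, (iii) follows.
\end{proof}

\subsection{Control of the mean scalar curvature}

Let us call an irreducible curve $\gamma\subset X$ \emph{outgoing} if $f(\gamma)$ is a curve passing through $p_1$.

\begin{lemma}\label{dom}
Let $F$ be one of the divisors $Q_i$, $E_i$. Then $MH-F$ is pseudoeffective, and it is non-negative on every outgoing curve $\gamma$.
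\end{lemma}
\begin{proof}
It is enough to find a hypersurface section $G$ of $Y$, of degree at most $M$, such that $f^*G-F$ is effective and does not contain $\gamma$. For $Q_i$ take a general hyperplane through $p_i$. For $E_6$ take $G=T$, which misses $p_1$.

Let $F=E_i$ with $i\leq5$. The hypersurface cones over $\rho(C_i)$ have degree at most $M$. They cut out this curve as a set, and as a scheme at its smooth points. If $f(\gamma)\neq\rho(C_i)$, take a cone not containing $f(\gamma)$. Otherwise a general point of $\gamma$ is a normal direction at a smooth point of $\rho(C_i)$, and we take a cone that is not tangent to this direction.
\end{proof}

We have $K_X=f^*K_Y+2\sum Q_i+\sum E_i$. By the lemma there is a constant $M'>0$, independent of $m$, such that both classes $M'H\pm K_X$ are pseudoeffective. We now fix a real number $\Lambda\geq1$ and assume that
\begin{equation}\label{m}
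m\geq\max(506M,\ 6\Lambda M').
\end{equation}

\begin{proposition}\label{cone}
Every K\"ahler class $\alpha$ on $X$ satisfies $\Lambda|\hat s_\alpha|\leq2/\epsilon$. Moreover $\alpha\cdot\gamma\geq\epsilon H\cdot\gamma$ for every outgoing curve $\gamma$.
\end{proposition}
\begin{proof}
By Lemma \ref{lock}(i), the sum of the coefficients of $D$ is less than $(127+126)\epsilon_6=253\epsilon_6$, and $\epsilon<2\epsilon_6$. Write
$$\alpha-\frac{m\epsilon}{4}H=(\alpha_0-m\epsilon_6H)+\Big(\frac{m\epsilon_6}2H-D\Big)+\frac m4(2\epsilon_6-\epsilon)H .$$
By Lemma \ref{lock}(iii), Lemma \ref{dom} and \eqref{m}, each term on the right is pseudoeffective and non-negative on outgoing curves. Since $m\geq4$, this proves the second assertion. Intersecting with $\alpha^2$ we also get
$$|K_X\cdot\alpha^2|\leq M'H\cdot\alpha^2\leq\frac{4M'}{m\epsilon}\,\alpha^3 .$$
Hence $|\hat s_\alpha|\leq12M'/(m\epsilon)$, and we conclude by \eqref{m}.
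\end{proof}

\section{Slope instability and scalar curvature}

\subsection{Test configurations and the minimum of the scalar curvature}

Let $\alpha$ be a K\"ahler class on $X$. We only need test configurations $(\cX,\cA)$ of the following kind. The fourfold $\cX$ is obtained from $X\times\PP^1$ by blowing up smooth centres over $X\times\{0\}$, and its central fibre has simple normal crossings. The class $\cA=\alpha-\cD$, with $\cD$ an effective exceptional $\RR$-divisor, is non-negative on all curves of the central fibre. Set
$$V=-\tfrac14\cA^4,\qquad W=K_{\cX/\PP^1}\cdot\cA^3,\qquad \DF=W-\hat s_\alpha V.$$
Up to a positive factor, $\DF$ is the Donaldson-Futaki invariant. We have $V\geq0$, because $-\cA^4=\sum_{i=0}^3\cD\cdot\cA^i\cdot\alpha^{3-i}$.

The next statement is a variant of Donaldson's lower bound \cite{Do}, and follows quickly from known results. Related obstructions to positive scalar curvature are studied in \cite{Sha}.

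\begin{proposition}\label{minscal}
Every K\"ahler metric $\omega\in\alpha$ satisfies $V\min_X\Scal(\omega)\leq W$. If $\DF<0$, the K-energy of $\alpha$ is unbounded from below.
\end{proposition}
\begin{proof}
There is an effective exceptional $\RR$-divisor $\cD'$ such that $\alpha-\cD'$ is ample over $\PP^1$. Replacing $\cD$ by $(1-\theta)\cD+\theta\cD'$ with $\theta>0$ small, we may assume by continuity that $\cA$ is relatively K\"ahler.

Let $\mathsf M$ and $\mathsf E$ be the K-energy and the Monge-Amp\`ere energy on $\omega$-potentials. They vanish at $0$, and
$$d\mathsf M_\varphi(\psi)=\int_X\psi\,(\hat s_\alpha-\Scal(\omega_\varphi))\,\omega_\varphi^3,\qquad d\mathsf E_\varphi(\psi)=\int_X\psi\,\omega_\varphi^3.$$
Let $\varphi\leq0$ be a smooth K\"ahler potential and $v$ the initial velocity of the weak geodesic from $0$ to $\varphi$. The geodesic is pointwise convex in time and $\mathsf E$ is affine along it. So $v\leq\varphi\leq0$ and $\int v\,\omega^3=\mathsf E(\varphi)$. The convexity and sub-slope inequality of R.\ Berman and B.\ Berndtsson \cite[Section 3]{BB} give $\mathsf M(\varphi)\geq\int v\,(\hat s_\alpha-\Scal(\omega))\,\omega^3$. With $s_0=\min\Scal(\omega)$ we deduce
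\begin{equation}\label{ME}
\mathsf M(\varphi)\geq(\hat s_\alpha-s_0)\,\mathsf E(\varphi).
\end{equation}

Choose a smooth $S^1$-invariant relatively K\"ahler form $\Omega\in\cA$ and write $\Omega+[\cD]=\omega+dd^c\Phi$. Since $\cD$ is effective we can normalize $\Phi\leq0$. The restrictions of $\Phi$ to the fibres form a ray of K\"ahler potentials $\varphi_t\leq0$, where $t$ is the logarithmic parameter on the base. The slope formulas of \cite{DR,SD1} state that
$$\lim_{t\to\infty}\mathsf E(\varphi_t)/t=-V,\qquad\lim_{t\to\infty}\mathsf M(\varphi_t)/t\leq\DF.$$
The second assertion follows. By \eqref{ME} we also have $W-\hat s_\alpha V\geq-(\hat s_\alpha-s_0)V$, which is the first one.
\end{proof}

\subsection{Computation of the Donaldson-Futaki invariant}

We recall the intersection numbers on the blow-up of a smooth curve $Z$ in a fourfold. Let $\cF$ be the exceptional divisor and $\nu$ the degree of the normal bundle. For $(1,1)$-classes $B,K$ on the fourfold and $b\in\RR$,
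\begin{equation}\label{blow}
\begin{aligned}
(B-b\cF)^4&=B^4-4b^3\,B\cdot Z+b^4\nu,\\
(K+2\cF)\cdot(B-b\cF)^3&=K\cdot B^3+6b^2\,B\cdot Z-b^3(K\cdot Z+2\nu).
\end{aligned}
\end{equation}

Let $\alpha$ be any K\"ahler class on $X$. Let $\cX$ be the blow-up of $X\times\PP^1$ along $\Gamma\times\{0\}$, with exceptional divisor $\cE$, and put $\cA=\alpha-\epsilon\cE$. This is the deformation to the normal cone used by J.\ Ross and R.\ Thomas \cite{RT} to define slope stability.

\begin{lemma}
The class $\cA$ is non-negative on the curves of the central fibre.
\end{lemma}
\begin{proof}
The class $-\cE|_\cE$ is the tautological class of $N_\Gamma^*\oplus\cO$, which is nef by Lemma \ref{gamma}. So $\cA|_\cE$ is nef. Any other curve of the central fibre is the strict transform $\gamma'$ of a curve $\gamma\neq\Gamma$ of $X$, and we may assume that $\gamma$ meets $\Gamma$.

If $f(\gamma)=p_1$, then $\gamma\subset Q$. The strict transform of $Q$ is isomorphic to $Q$, and $\cA$ restricts on it to $\alpha|_Q-\epsilon\Gamma=(u-15\epsilon)L$. This class is nef because $\alpha\cdot\Gamma>0$.

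Otherwise $\gamma$ is outgoing. The pull-back of a general hyperplane through $p_1$ contains $\Gamma$ and not $\gamma$, so $\cE\cdot\gamma'\leq H\cdot\gamma$. Then $\cA\cdot\gamma'\geq0$ by Proposition \ref{cone}.
\end{proof}

By Lemmas \ref{gamma} and \ref{lock}(ii), we have $0<\alpha\cdot\Gamma<15\epsilon$. Formula \eqref{blow} gives
\begin{align*}
V&=\epsilon^3\,\alpha\cdot\Gamma+\tfrac{15}2\epsilon^4<\tfrac{45}2\epsilon^4,\\
W&=6\epsilon^2\,\alpha\cdot\Gamma-(210-60)\epsilon^3<-60\epsilon^3.
\end{align*}
Therefore
\begin{equation}\label{key}
W<-\frac2\epsilon V.
\end{equation}
Together with Propositions \ref{cone} and \ref{minscal}, this yields $\DF<0$, and $\min\Scal(\omega)<-2/\epsilon\leq-\Lambda|\hat s_\alpha|$ for all $\omega\in\alpha$. Since $\Lambda\geq1$, the scalar curvature of $\omega$ is not constant.

An extremal metric with non-constant scalar curvature yields a non-zero holomorphic vector field with zeros. Then a linear algebraic group of positive dimension acts faithfully on the manifold, which is consequently uniruled \cite{Ma}. We have reached our main result.

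\begin{theorem}\label{main}
Let $Y$ be a polyhedral threefold, for instance a projective threefold with $b_2=1$, and let $\Lambda\geq1$. There exist a projective threefold $X$ and a birational morphism $X\to Y$ with the following properties.
\begin{enumerate}
\item[(i)] One smooth curve $\Gamma\subset X$ slope destabilizes all the K\"ahler classes.
\item[(ii)] The K-energy is unbounded from below in every K\"ahler class.
\item[(iii)] Every K\"ahler metric $\omega$ on $X$ satisfies $\min_X\Scal(\omega)<-\Lambda\,|\hat s_{[\omega]}|$.
\end{enumerate}
In particular $X$ has no cscK metric. If $Y$ is not uniruled, $X$ has no extremal metric.
\end{theorem}

\subsection{Higher dimension and corollaries}

\begin{corollary}\label{alldim}
For all integers $n\geq3$ and $0\leq\kappa\leq n$, there is a projective manifold of dimension $n$ and Kodaira dimension $\kappa$ that has no extremal metric in any K\"ahler class. For $n=3$ it can be chosen simply connected.
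\end{corollary}
\begin{proof}
For $n=3$, apply Theorem \ref{main} to the four examples of Section \ref{poly}. The Kodaira dimension and the fundamental group are birational invariants.

For $n>3$, consider $X\times Z$, where $X$ is one of these threefolds and $Z$ is a product of $n-3$ curves of genus $1$ or $2$. Every value of $\kappa$ occurs. Since $b_1(X)=0$, any K\"ahler class on $X\times Z$ contains a product metric. On potentials pulled back from $X$, its K-energy is a positive multiple of the K-energy of $X$, so it is unbounded from below. A cscK metric would minimize it \cite{BB}. Finally $X\times Z$ is not uniruled, so any extremal metric on it would be cscK.
\end{proof}

As recalled at the beginning, there is no such example in dimension $2$, and there is clearly none in dimension $1$.

If $Y$ is a smooth sextic, it has a K\"ahler-Einstein metric and no holomorphic vector field. In the absence of vector fields, the blow-up of a cscK manifold along a submanifold is again cscK \cite{BJT}. So $X^\flat$ has a cscK metric, and we obtain the following.

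\begin{corollary}
There are two projective threefolds of general type, related by flopping disjoint $(-1,-1)$-curves, of which exactly one admits a cscK metric.
\end{corollary}

The morphism $X\to Y$ also shows that the existence theorem of \cite{BJT} for resolutions of Fano type does not extend to all projective resolutions, even over a smooth K\"ahler-Einstein base.

\section{Small deformations}

The curve $\Gamma$ exists because $\Sigma$ is in special position, and one could hope to recover a cscK metric by deforming $X$ slightly. We show that this fails when $b_2(Y)=1$, which we assume in this section.

\subsection{Description of the nearby threefolds}

Let $(X_t)$ be a deformation of $X=X_0$. Resolving the base, we may assume that it is smooth. We use two classical facts.
\begin{itemize}
\item A compact submanifold whose normal bundle has $H^1=0$ extends to a family of submanifolds of the nearby fibres, uniquely if moreover $H^0=0$ \cite{Ko}.
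\item A small deformation of a blow-up along a submanifold is the blow-up of a deformation along a deformation of the centre \cite{FN,Ho}.
\end{itemize}
By the first fact the $18$ flopped curves extend, and flopping them in family gives a deformation of $X^\flat$. By the second, it comes from deformations $Y_t$, $p_{i,t}$, $C_{i,t}$ of our data. By uniqueness, the curves to be flopped are still the sides of the triangles. So $X_t$ is obtained as in Section \ref{three}, with a set $\Sigma_t$ of $225$ points close to $\Sigma$. Formulas \eqref{class}--\eqref{restr} remain valid.

Since $H^2(Y,\cO)=H^1(Y,H)=0$, the bundle $H$ extends and stays very ample. Let $Z_t$ be the blow-up of $Y_t$ at $p_{6,t}$ and then along $C_{6,t}$ only. The strict transform of $T$ in $Z_0$ is isomorphic to $T_1$ and has class $H-P_6-E_6$. Its normal bundle is $(1-m)H+e$, and
$$H^1(T_1,(1-m)H+e)=H^1(T,(1-m)H)=0$$
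by Kodaira vanishing. So it extends to $Z_t$. Its image $T_t\subset Y_t$ has class $H$, contains the image of $C_{6,t}$ and misses $p_{1,t}$. A general hyperplane section $\ell_t$ of $T_t$ satisfies $E_6\cdot\ell_t'=mH\cdot\ell_t$, as intersection numbers are constant in $t$.

These are all the facts used in Section \ref{S2}. Hence Lemma \ref{lock} and Proposition \ref{cone} hold on $X_t$ for $t$ small, with the same constants. Note that $X_t$ is K\"ahler with $h^{2,0}=0$, so it is projective.

\subsection{Construction of a second test configuration}

We drop the index $t$ and let $\alpha$ be any K\"ahler class. Let $\cX_1$ be the blow-up of $X\times\PP^1$ along $Q\times\{0\}$, with exceptional divisor $\cE$, and put $\cA_1=\alpha-\epsilon\cE$. Let $\delta_1,\delta_2,\delta_3>0$ be the degrees of $\alpha$ on the flopped curves over $p_1$, and let $\lambda_1,\lambda_2,\lambda_3$ be the strict transforms of these curves in the central fibre. Each $\lambda_j$ meets $\cE$ transversally at one point $q_j$, and
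$$N_{\lambda_j}\simeq\cO(-1)^{\oplus3},\qquad K_{\cX_1/\PP^1}\cdot\lambda_j=1,\qquad\cA_1\cdot\lambda_j=\delta_j-\epsilon.$$
Let $\cX$ be the blow-up of $\cX_1$ along the $\lambda_j$, with exceptional divisors $\cF_j$, and put
$$\cA=\cA_1-\sum_jb_j\cF_j,\qquad b_j=\max(\epsilon-\delta_j,0)\in[0,\epsilon].$$

\begin{lemma}
The class $\cA$ is non-negative on the curves of the central fibre.
\end{lemma}
\begin{proof}
On $\cF_j\simeq\PP^1\times\PP^2$ it has bidegree $(\delta_j-\epsilon+b_j,\,b_j)$, so it is nef.

The class $\xi=-\cE|_\cE$ is the tautological class of $\cO\oplus\cO(2L)$ over $Q$. Its sections are spanned by the conics and by the equation of the surface in which $\cE$ meets the strict transform of $X\times\{0\}$. The points $q_j$ lie on this surface, above three non-collinear points of the plane. So for each $J\subset\{1,2,3\}$ the ideal of $\{q_j\}_{j\in J}$ is generated by sections of $\xi$, and $\xi-\sum_{j\in J}\cF_j$ is nef on the strict transform of $\cE$. By convexity so is $\epsilon\xi-\sum b_j\cF_j$, and hence so is $\cA$.

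It remains to consider a curve $\gamma'$ that meets $\cE\cup\bigcup\cF_j$ without being contained in it. Its image $\gamma\subset X$ is outgoing. Pulling back a general hyperplane through $p_1$ to the strict transform of $X\times\{0\}$, we get $(\cE+\sum\cF_j)\cdot\gamma'\leq H\cdot\gamma$. Then $\cA\cdot\gamma'\geq0$ by Proposition \ref{cone}.
\end{proof}

For $0\leq x\leq\epsilon$, formula \eqref{restr} and the inequalities $0<u<16\epsilon$ give
\begin{align*}
v(x)&:=Q\cdot(\alpha-xQ)^2=(u+2x)^2-225\epsilon^2\leq99\epsilon^2,\\
w(x)&:=K_X\cdot Q\cdot(\alpha-xQ)=225\epsilon-(u+2x)\geq207\epsilon.
\end{align*}
On $\cX_1$ one has the polynomial identity in $\alpha$ and $c$
$$-\tfrac14(\alpha-c\cE)^4=3\int_0^c(c-x)\,Q\cdot(\alpha-xQ)^2\,dx .$$
Differentiating it in $c$ computes $\cE\cdot\cA_1^3$, and differentiating in $\alpha$ computes $K_X\cdot\cA_1^3$. Their sum is $K_{\cX_1/\PP^1}\cdot\cA_1^3$. Using \eqref{blow} for the curves $\lambda_j$, we obtain
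\begin{align*}
V&=3\int_0^\epsilon(\epsilon-x)v(x)\,dx-\tfrac14\sum_jb_j^4\ \leq\ \tfrac{297}2\epsilon^4,\\
W&=3\int_0^\epsilon v(x)\,dx-6\int_0^\epsilon(\epsilon-x)w(x)\,dx-\sum_jb_j^3\ \leq\ -324\epsilon^3.
\end{align*}
So \eqref{key} holds again. By Proposition \ref{minscal} this forces $V>0$, and we conclude as before.

\begin{theorem}\label{defo}
If $b_2(Y)=1$, properties (ii) and (iii) of Theorem \ref{main} hold for all sufficiently small deformations of the threefold $X$ constructed above. In particular, there is a simply connected projective threefold of general type such that neither it nor any of its small deformations admits an extremal K\"ahler metric.
\end{theorem}

We end with two questions that our method does not settle. We do not know whether a large deformation of $X$ can carry a cscK metric. We also do not know whether every birational class of dimension at least $3$ contains a manifold without cscK metrics. The polyhedral assumption is what keeps the exceptional divisors small compared with $1/|\hat s_\alpha|$ over the whole K\"ahler cone, and we have no such control near a round part of the boundary of the nef cone of $Y$.

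\end{document}
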